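\documentclass[12pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\proj}{\operatorname{proj}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Ap}{\operatorname{Ap}}
\newcommand{\low}{\operatorname{Low}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\X}{\mathcal X}
\newcommand{\HH}{\mathcal H}
\newcommand{\G}{\mathbb G}
\newcommand{\R}{\mathbb R}

\begin{document}
\title{Faithful actions and contractible stability spaces for threefold flops}
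\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every flopping contraction of a Gorenstein terminal threefold the fundamental group of the associated affine hyperplane arrangement acts faithfully on the derived category, and that the principal component of the space of normalised stability conditions is contractible. We also show that every restriction of an affine reflection arrangement of type ADE is a $K(\pi,1)$ arrangement. The proof rests on a strong form of tilting-connectedness: among the tilting complexes reachable by mutation, the summands with no positive extensions to a fixed object span a contractible complex, if there are any. To obtain it we follow the top cohomology of that object through a combinatorial model for mutations.
\end{abstract}

\tableofcontents

\section{Introduction}

A tilting complex over an algebra can be changed one summand at a time by mutation \cite{AI}. A sequence of mutations that ends with the original endomorphism algebra gives an element of the derived Picard group. To read off the group, one has to know which complexes are reached and which sequences return to their starting point. Nordskova \cite{N} determined the group in this way for symmetric representation-finite algebras of type $D$, following Zvonareva \cite{Z} in type $A$. She records each mutation in a combinatorial model and uses Aihara's tilting-connectedness theorem \cite{Aih} to bring any complex back to a standard one. The relations come from a separate faithfulness theorem \cite{NV}. Here we also record mutations in a combinatorial model, and we prove a tilting-connectedness statement strong enough to imply faithfulness.

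Our application is to threefold flops. Let $X\to\operatorname{Spec}R$ be a flopping contraction, where $R$ is complete local and $X$ is Gorenstein terminal. A general hyperplane section determines an extended Dynkin diagram $\Delta$ and a set $J$ of its vertices. Restricting the affine reflection arrangement of $\Delta$ to the subspace defined by $J$ gives an infinite arrangement $\HH_J$, with complexified complement $\mathcal M_J$. Iyama and Wemyss \cite{IW} showed that $\pi_1(\mathcal M_J)$ acts on $\mathrm D^b(\operatorname{coh}X)$ by compositions of mutation functors. Extending work of Toda \cite{To}, Hirano and Wemyss \cite{HW2} showed that a component $\Stab_n^\circ$ of the space of normalised stability conditions covers $\mathcal M_J$. Their work leaves open whether the action is faithful and whether $\Stab_n^\circ$ is contractible.

The finite analogue, which involves only the flop functors, was settled by Hirano and Wemyss \cite{HW1}, building on Deligne \cite{De} and on Brav and Thomas \cite{BT}. That argument needs a longest element, which an infinite arrangement does not have. For surfaces of type $A$ the affine statement is due to Ishii, Ueda and Uehara \cite{IUU}. On the topological side, $\mathcal M_\varnothing$ is aspherical by Paolini and Salvetti \cite{PS}, and a recent preprint \cite{OAI} proves the $K(\pi,1)$ conjecture for all Artin groups. These theorems do not cover $\HH_J$, which is usually not a reflection arrangement, and asphericity does not pass to restrictions in general \cite{AMR}. To our knowledge, both questions have remained open for general flops.

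In this paper we answer both. Let $\Pi$ be the completed preprojective algebra of $\Delta$ and let $e=\sum_{i\notin J}e_i$. We call $\Lambda$ a \emph{lift} of $e\Pi e$ in two cases. Either $\Lambda=e\Pi e$, or $\Lambda$ is module-finite over a complete local noetherian ring and $\Lambda/x\Lambda\cong e\Pi e$ for a $\Lambda$-regular element $x$ of the maximal ideal.

\begin{theorem*}[Theorem \ref{thm:main}]
Let $\Delta$ be an extended Dynkin diagram of type ADE and let $J\subset\Delta$ omit at least two vertices.
\begin{enumerate}
\item The space $\mathcal M_J$ is a $K(\pi,1)$.
\item Over any lift $\Lambda$ of $e\Pi e$, a sequence of irreducible silting mutations starting at $\Lambda$ returns to $\Lambda$ if and only if the corresponding path in $\mathcal M_J$ is a null-homotopic loop.
\item For every flopping contraction as above, $\pi_1(\mathcal M_J)\to\Aut\mathrm D^b(\operatorname{coh}X)$ is injective and $\Stab^\circ_n$ is contractible.
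\end{enumerate}
\end{theorem*}

The proof has three ingredients. The first is a simplicial complex $\X$ whose top simplices are the mutation sequences up to homotopy. Each vertex $v$ carries a complex $P_v$ of projective modules (Section \ref{sec:model}). The second is tilting-connectedness near a simplex. The tilting complexes with no positive extensions to a given object $E$ can be mutated down to a least one, and the top cohomology of $E$ tells which mutations are available. The third is the height $\dim\Hom(P_v,E)$, normalised by the rank of $P_v$. It does not increase under a projection that models these downward mutations (Section \ref{sec:heights}). Morse theory then shows that $\X$ is contractible and that $P_v$ determines $v$.

Several of these ideas come from elsewhere. Detecting mutations in extreme cohomology is the technique of \cite{Aih,BT,NV,HW1}. Our height is the support function of a polytope of the kind studied in \cite{BKT}, and the Morse theory is that of Bestvina and Brady \cite{BB}. Heights measured against a harmonic function are the theme announced in the title of \cite{OAI}. We have not been able to compare the two arguments in detail, and we claim no priority for that idea or for the case $J=\varnothing$. Convexity is also used to approach contractibility for K3 categories in \cite{K3}.

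\subsection{Possible generalisations}
We do not prove that every silting complex over $\Lambda$ is reachable by mutation up to shift. So we describe neither the whole derived Picard group nor possible further components of the stability manifold. It would also be interesting to treat restrictions of Tits cones of wild type, where links of simplices need not be of finite type.

\subsection{Notations and conventions}
The ground field is algebraically closed, and it is $\mathbb C$ whenever threefolds are involved. Modules are left modules, and $(-)^*$ is the vector space dual. We identify a diagram with its set of vertices. The words \emph{alcove} and \emph{face} refer to $\HH_J$, while \emph{chamber} means a top-dimensional simplex of $\X$.

\section{Preliminaries}

\subsection{Affine preprojective algebras}
Let $\A$ be the category of finite length $\Pi$-modules, with simples $S_i$, and let $\D$ be its bounded derived category. For $K\subset\Delta$ let $\A_K$ consist of the modules whose composition factors are among the $S_i$, $i\in K$. We say that $M$ has \emph{no $K$-top} if $\Hom(M,S_i)=0$ for all $i\in K$, and dually for the socle.

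We identify $K_0(\D)$ with the affine root lattice, so that $[S_i]=\alpha_i$. The minimal imaginary root $\delta=\sum\delta_i\alpha_i$ spans the radical of the form $(-,-)$, and $1\le\delta_i\le6$. The category $\D$ is $2$-Calabi--Yau, and by \cite{CB}
\begin{equation}\label{eq:CB}
([M],\alpha_i)=\dim\Hom(M,S_i)+\dim\Hom(S_i,M)-\dim\Ext^1(M,S_i).
\end{equation}
Let $W$ and $\Br$ be the Coxeter and Artin groups of $\Delta$. Write $t_w\in\Br$ for the positive lift of $w\in W$, and put $t_i=t_{s_i}$. For $K\subsetneq\Delta$ let $w_K$ be the longest element of $W_K$, and put $t_K=t_{w_K}$.

\begin{theorem}[\cite{IR,BIRS}]
Let $I_i=\Pi(1-e_i)\Pi$. The functors $t_i=\RHom(I_i,-)$ are autoequivalences of $\mathrm D^b(\operatorname{mod}\Pi)$ and of $\D$. They satisfy the braid relations and act on $K_0(\D)$ as the reflections $s_i$. For a reduced word $w=s_{i_1}\cdots s_{i_l}$ we have $t_w^{-1}=I_w\otimes^{\mathrm L}_\Pi-$, where $I_w=I_{i_l}\cdots I_{i_1}$ is a tilting module of projective dimension at most one on each side. Moreover, $I_{w_K}=\Pi(1-e_K)\Pi$, where $e_K=\sum_{i\in K}e_i$.
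\end{theorem}

We use the following consequences. Here $K\subsetneq\Delta$.
\begin{itemize}
\item[(P1)] The functor $t_i$ fixes $\Pi e_j$ for $j\ne i$. It also fixes every $M$ with $\RHom(S_i,M)=0$.
\item[(P2)] The functor $t_w^{-1}$ preserves $\D^{\le0}$, and $H^0(t_w^{-1}E)=H^0(t_w^{-1}H^0E)$ for $E\in\D^{\le0}$. By the Brenner--Butler theorem, the modules that $t_w^{-1}$ sends to $\A[1]$ and to $\A$ form a torsion pair. We write $\mathsf t_wM$ for the torsion part of $M$. It lies in $\A_K$ if $w\in W_K$.
\item[(P3)] We have $t_K^{-1}\A_K\subset\A_K[1]$. Hence, if $H^p(E)\in\A_K$ for all $p>0$, then $t_K^{-r}E\in\D^{\le0}$ for $r\gg0$.
\item[(P4)] For $E\in\D^{\le0}$, we have $t_KE\in\D^{\le0}$ if and only if $H^0E$ has no $K$-top.
\end{itemize}
For (P3) and (P4), note that $I=I_{w_K}$ is idempotent and annihilates $\A_K$. So $I\otimes M$ vanishes for $M\in\A_K$, and it has no $K$-top for any $M$. For the remaining implication of (P4), use $H^1(t_KE)=\Ext^2(\Pi/I,H^0E)=\Hom(H^0E,\Pi/I)^*$.

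\subsection{Deligne groupoids}
Let $\HH$ be a locally finite real arrangement. A \emph{path} is a sequence of wall crossings, each with a sign. A \emph{minimal gallery} is a positive path that crosses no hyperplane twice. The \emph{Deligne groupoid} $\G(\HH)$ has the regions as objects. It is generated by the positive crossings, and minimal galleries with the same ends are identified. It is equivalent to the fundamental groupoid of the complexified complement \cite{Sa,Pa}. Complex conjugation acts on it by changing all signs.

\begin{theorem}[Deligne \cite{De}]\label{thm:De}
Let $\HH$ be finite, central and simplicial. Then its complexified complement is aspherical. Let $Z$ be the set of morphisms of $\G(\HH)$ starting at a fixed region, and write $z\le z'$ if $z'$ continues $z$ by a positive path.
\begin{enumerate}
\item The poset $Z$ is a lattice, graded by the signed number $\ell$ of crossings.
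\item Let $z^+$ be the continuation of $z$ by a minimal gallery to the opposite region. Then $z\mapsto z^+$ is an automorphism of $Z$, and $[z,z^+]$ consists of the continuations of $z$ by minimal galleries.
\item The continuations of $z$ that cross only hyperplanes containing a given face of its region form an order-convex sublattice.
\item For a set $D$ of walls of $z$, let $z_D$ be the element from which $z$ is reached by a minimal gallery crossing exactly the hyperplanes that contain the intersection of these walls. The elements $z_i=z_{\{i\}}$ are the lower covers of $z$, and $z_D=\bigwedge_{i\in D}z_i$.
\end{enumerate}
\end{theorem}

The affine Weyl group acts on $\mathbb E=\{\lambda\in(\R^\Delta)^*:\lambda(\delta)=1\}$, with fundamental alcove $A_0$. Put
\[
\mathbb E_J=\{\lambda\in\mathbb E:\lambda(\alpha_j)=0\text{ for }j\in J\}.
\]
The arrangement $\HH_J$ consists of the traces on $\mathbb E_J$ of the root hyperplanes not containing it. Its faces are the simplices of the Coxeter complex that lie in $\mathbb E_J$. In particular, each vertex has a \emph{type} $i\in\Delta$. The \emph{cotype} of a face is the set of types that do not occur among its vertices. The base alcove $A_*$ is the face of $A_0$ of cotype $J$.

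\subsection{Flops}
The following statement collects what we need about threefolds.

\begin{theorem}[\cite{VdB,IW,HW2}]\label{thm:flop}
Let $X\to\operatorname{Spec}R$ be a flopping contraction, with $R$ complete local and $X$ Gorenstein terminal.
\begin{enumerate}
\item There is an equivalence $\mathrm D^b(\operatorname{coh}X)\simeq\mathrm D^b(\operatorname{mod}\Lambda)$, where $\Lambda=\End_R(N)$ is a lift of $e\Pi e$ for suitable $\Delta$ and $J$. The element $x$ defines a general hyperplane section.
\item Each alcove $A$ carries an algebra $\Lambda_A$, with $\Lambda_{A_*}=\Lambda$. Its indecomposable projectives are matched with the walls of $A$ by reduction modulo $x$. A positive crossing from $A$ to $A'$ carries the equivalence $\RHom(T,-)$, where $T$ is the left mutation of $\Lambda_A$ at that wall and $\End(T)\cong\Lambda_{A'}$. These equivalences define a homomorphism $\rho\colon\pi_1(\mathcal M_J)\to\Aut\mathrm D^b(\operatorname{mod}\Lambda)$.
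\item Let $\D_X$ be the subcategory of complexes with finite length cohomology. Let $\Stab_n^\circ$ be the principal component of the space of stability conditions on $\D_X$ in which the class of a point has central charge $\sqrt{-1}$. Then $\Stab^\circ_n$ is the covering of $\mathcal M_J$ associated with the kernel of $\gamma\mapsto\rho(\gamma)|_{\D_X}$.
\end{enumerate}
\end{theorem}

\section{Chambers and mutations}\label{sec:model}

\subsection{The complex}
Let $Z$ be the set of morphisms of $\G(\HH_J)$ starting at $A_*$. Take $z\in Z$ and a face $F$ of the alcove where $z$ ends. The \emph{residue} of $z$ at $F$ is the set of continuations of $z$ that cross only hyperplanes containing $F$.

\begin{definition}
The complex $\X=\X_J$ has one simplex for each pair consisting of a face $F$ and a residue at $F$. This simplex is a copy of $F$, and its faces are given by the larger residues. The chambers of $\X$ are the elements of $Z$.
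\end{definition}

\begin{lemma}\label{lem:nerve}
The complex $\X$ is a connected simplicial complex, homotopy equivalent to the universal cover of $\mathcal M_J$. The chambers containing a given simplex form a lattice as in Theorem \ref{thm:De}.
\end{lemma}

\begin{proof}
Let $\HH_F$ be the finite simplicial arrangement of hyperplanes containing $F$. Deleting the other hyperplanes gives a functor $\G(\HH_J)\to\G(\HH_F)$, left inverse to the natural functor in the other direction. So residues are the lattices of Theorem \ref{thm:De}. If $F$ and $F'$ are faces of one alcove, this functor takes paths around $F'$ to paths around the face spanned by $F$ and $F'$. Hence residues through a chamber intersect in residues, and a simplex is determined by its vertices.

For each face $F$, take the open set of points of $\mathcal M_J$ whose real part lies in the open star of $F$. It is homotopy equivalent to the complexified complement of $\HH_F$, so it is aspherical and $\pi_1$-injective. The components of its preimage in the universal cover are therefore contractible, and they are indexed by the residues at $F$. Those belonging to vertices form a good cover with nerve $\X$, as in \cite{CD}.
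\end{proof}

For a chamber $z$ we write $J_z$ for its cotype. Its walls are indexed by $\Delta\setminus J_z$, the wall $i$ being opposite to the vertex of type $i$. The chamber $z_D$ is defined whenever $D\subset\Delta\setminus J_z$ and $J_z\cup D\neq\Delta$.

\subsection{Tilting complexes}
Each alcove $A$ of $\HH_J$ is a face of a unique alcove $y_AA_0$ of the Coxeter complex on which all $\alpha_j$, $j\in J$, are positive. For two alcoves $A,A'$ with cotypes $J_A,J_{A'}$, put $w=y_A^{-1}y_{A'}$. Its length is the number of root hyperplanes separating $A$ from $A'$, so these lengths add along minimal galleries. Assigning $t_w$ to a minimal gallery from $A$ to $A'$ therefore defines a braid $b_z\in\Br$ for each chamber $z$. We have:
\begin{itemize}
\item[(B1)] The element $w$ takes the simple roots of $J_{A'}$ to those of $J_A$. Hence $t_wt_{J_{A'}}=t_{J_A}t_w$. By (P2), $t_w$ also takes the corresponding simple modules to each other.
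\item[(B2)] If $A$ and $A'$ share a face of cotype $K$, then $w\in W_K$. If they are opposite at this face, then $t_wt_{J_{A'}}=t_K$.
\end{itemize}
For $J=\varnothing$ we have $Z=\Br$, and the simplices are the cosets of the proper standard parabolic subgroups. By (B2), the assignment $z\mapsto b_z$ induces a type-preserving simplicial map $\X_J\to\X_\varnothing$.

For a vertex $v$ of type $i$ of a chamber $z$, put
\[
P_v=b_z(\Pi e_i),\qquad \delta_v=\delta_i,\qquad P_z=\bigoplus_{v\in z}P_v.
\]
By (P1) and (B2), $P_v$ does not depend on $z$. The number $\delta_v$ is the Euler pairing of $P_v$ with $\delta$, so it depends only on $P_v$.

By (B1) we have $\RHom(P_v,S_j)=0$ for $j\in J$. So the minimal form of $P_z$ lies in $\mathrm K^b(\add\Pi e)=\mathrm K^b(\proj e\Pi e)$. The same argument applied to $b_z^{-1}(\Pi e)$ shows that $P_z$ generates this category. Thus $P_z$ is a tilting complex over $e\Pi e$.

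\begin{lemma}\label{lem:mut}
The complex $P_{z_i}$ is the left mutation of $P_z$ at the vertex of type $i$. For every lift $\Lambda$, following any path from $A_*$ to $z$ by mutations of $\Lambda$ gives a silting complex $T_z$ that depends only on $z$. Moreover, $T_z\cong T_{z'}$ if and only if $P_z\cong P_{z'}$.
\end{lemma}

\begin{proof}
Put $L=J_z\cup\{i\}$. By (B1) and (B2), after applying $b_z^{-1}$ the new summand of $P_{z_i}$ becomes $Y=I_{w_L}e_{i'}$ for some $i'\in L$. The common summands add up to $\Pi(1-e_L)$. Take a minimal projective resolution $0\to Q_1\to Q_0\to Y\to0$. Then $Q_0\in\add\Pi(1-e_L)$. For $j\notin L$ we have $\Ext^1(Y,S_j)=\Hom(S_j,\Pi e_{i'}/Y)^*=0$, and for $j\in J_z$ this group vanishes by (B1). So $Q_1\in\add\Pi e_i$. Since $\Ext^1(Y,\Pi(1-e_L))=0$, the map $Q_1\to Q_0$ is a left $\add\Pi(1-e_L)$-approximation. As $Y$ is indecomposable and not a common summand, it is the mutation of $\Pi e_i$.

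The rest is a standard reduction argument (compare \cite{Ei}). Write a bar for reduction modulo $x$. For perfect complexes $T,T'$ over $\Lambda$ there are exact sequences
\[
0\to\Hom(T,T'[p])/x\to\Hom(\bar T,\bar T'[p])\to\Hom(T,T'[p+1]).
\]
By Nakayama's lemma, the positive extensions from $T$ to $T'$ vanish if and only if those from $\bar T$ to $\bar T'$ do. In that case $\Hom(\bar T,\bar T')=\Hom(T,T')/x$. So reduction preserves silting complexes, their indecomposable summands and approximations, and hence commutes with mutation. It also reflects the partial order on silting complexes \cite{AI}, so it is injective on them.
\end{proof}

\subsection{Local tilting-connectedness}

\begin{definition}
For $E\in\D$, let $\X(E)$ be the full subcomplex of $\X$ on the vertices $v$ with $\Hom(P_v,E[p])=0$ for all $p>0$. For a simplex $\sigma$ of $\X(E)$, let $U(\sigma)$ be the set of chambers of $\X(E)$ containing $\sigma$.
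\end{definition}

Put $E_z^k=(b_zt_{J_z}^k)^{-1}E$. For a vertex $v\in z$ of type $i$ we have $\Hom(P_v,E[p])=e_iH^p(E_z^k)$ for every $k$. By (P3), the chamber $z$ lies in $\X(E)$ if and only if $E_z^k\in\D^{\le0}$ for $k\gg0$. In that case we put $M_z=H^0(E^k_z)$, where $k$ is chosen large enough for part (2) below. When $J=\varnothing$, no choice is involved.

\begin{lemma}\label{lem:conn}
Let $\sigma$ be a simplex of $\X(E)$ of cotype $K$.
\begin{enumerate}
\item The set $U(\sigma)$ is non-empty and upward closed in the residue of $\sigma$.
\item Let $z\in U(\sigma)$ and $D\subset K\setminus J_z$. For $k\gg0$, the module $M_z$ has no $J_z$-top, and $z_D\in U(\sigma)$ if and only if $M_z$ has no $D$-top.
\item The set $U(\sigma)$ is closed under meets. In particular, $z\in U(\sigma)$ is its least element if and only if $\Hom(M_z,S_i)\neq0$ for all $i\in K\setminus J_z$.
\end{enumerate}
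\end{lemma}

\begin{proof}
(1) If $z'$ continues $z$ by a minimal gallery with element $w$, then $E_{z'}^k=t_w^{-1}E_z^k$ by (B1). So $U(\sigma)$ is upward closed by (P2). Let $u$ be obtained from a chamber $z\supset\sigma$ by applying $(-)^+$ in the residue of $\sigma$ exactly $r$ times. Then $E_u^r=t_K^{-r}b_z^{-1}E$ by (B1) and (B2). This lies in $\D^{\le0}$ for $r\gg0$ by (P3).

(2) By (B1) and (B2) we have $E_{z_D}^{k-1}=t_{J_z\cup D}E_z^k$. Apply (P4), including the case $D=\varnothing$.

(3) Let $z,z'\in U(\sigma)$ have an upper bound $u$. We use induction on $\ell(u)-\ell(z\wedge z')$. If $u$ equals $z$ or $z'$, there is nothing to prove. Otherwise $z\le u_i$ and $z'\le u_j$ for some $i,j$. Both $u_i$ and $u_j$ lie in $U(\sigma)$, so $u'=u_i\wedge u_j$ does too, by (2). The induction hypothesis with upper bound $u_i$ gives $z\wedge u'\in U(\sigma)$. With upper bound $u_j$ it then gives $z\wedge z'=(z\wedge u')\wedge z'\in U(\sigma)$. The last assertion follows, since a chamber that is not least has a lower cover in $U(\sigma)$.
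\end{proof}

The set $U(\sigma)$ need not be bounded below, but this can always be arranged.

\begin{lemma}\label{lem:bound}
Let $\sigma$ be a simplex of $\X(E)$, and fix finitely many vertices of its star, including those of $\sigma$. There is $E'\in\D$ such that $\Hom(P_v,E'[p])=0$ for these vertices and all $p\ge0$, and such that the set $U(\sigma)$ for $E\oplus E'$ has a least element.
\end{lemma}

\begin{proof}
Choose a chamber $z\supset\sigma$ such that each given vertex lies in a chamber $\ge z^+$. Put $E'=b_z(\bigoplus_{i\in K}S_i)$, where $K$ is the cotype of $\sigma$. The vanishing follows from (B2), (P3) and (P2). For $i\in K\setminus J_z$ and $k\gg0$, the module $H^0(t_{J_z}^{-k}S_i)$ has no $J_z$-top, and $S_i$ is its only composition factor outside $J_z$. So its top is $S_i$. By Lemma \ref{lem:conn}, $z$ is the least element of $U(\sigma)$ for $E'$. The set for $E\oplus E'$ is thus non-empty, bounded below and closed under meets.
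\end{proof}

\section{Heights on apartments}\label{sec:heights}

\subsection{A convex function}
Fix $K\subsetneq\Delta$. Let $V_K$ be the Euclidean space spanned by the $\alpha_i$, $i\in K$, with fundamental weights $\omega_i$ and closed dominant cone $C$. For $M\in\A$ and $\theta\in V_K$ put
\[
g_M(\theta)=\max\{(\theta,[M/N]) : N\subset M,\ N\in\A_K\}.
\]
This function is convex and positively homogeneous.

\begin{lemma}\label{lem:convex}
For $w\in W_K$ and $\theta\in wC$ we have $g_M(\theta)=(w^{-1}\theta,[H^0(t_w^{-1}M)])$. In particular, $g_M$ is additive in $M$.
\end{lemma}

\begin{proof}
For the torsion pair in (P2), the form $(\theta,-)$ is non-positive on torsion modules and non-negative on torsion-free modules in $\A_K$. So every submodule $N\in\A_K$ satisfies $(\theta,[N])\ge(\theta,[N\cap\mathsf t_wM])\ge(\theta,[\mathsf t_wM])$. The maximum is therefore attained at $N=\mathsf t_wM$.
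\end{proof}

The next lemma is the numerical content of a downward mutation.

\begin{lemma}\label{lem:fold}
Let $L\subset K$, and suppose that $M$ has no $L$-top. Let $\theta\in V_K$ satisfy $(\theta,\alpha_i)\le0$ for $i\in L$. Write $\theta=\theta'+\theta''$ with $\theta'\perp V_L$ and $\theta''=-\sum_{i\in L}a_i\alpha_i$.
\begin{enumerate}
\item We have $g_M(\theta'+s\theta'')\le g_M(\theta)$ for $0\le s\le1$.
\item Suppose that $\theta'=0$ and $g_M(\theta)\le0$. Then $t_iM\cong M$ whenever $a_i\neq0$, and $g_M(-\theta)\le0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The inverse of a Dynkin Cartan matrix has non-negative entries, so $a_i\ge0$.

(1) Choose $N$ attaining the maximum for $\theta'$. Enlarging $N$ by composition factors from $L$ does not change the value, so we may assume that $\bar M=M/N$ has no $L$-socle. It has no $L$-top either. By \eqref{eq:CB},
\begin{equation}\label{eq:fold}
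(\theta'',[\bar M])=\sum_i a_i\dim\Ext^1(\bar M,S_i)\ge0.
\end{equation}
Hence $g_M(\theta)\ge(\theta,[\bar M])\ge g_M(\theta')$, and convexity gives the claim.

(2) Let $L'=\{i:a_i\ne0\}$, and let $N$ be the largest submodule of $M$ in $\A_{L'}$. Then \eqref{eq:fold} holds for $\bar M=M/N$, and its left side is at most $g_M(\theta)\le0$. So $\Ext^1(\bar M,\A_{L'})=0$ and $N$ is a direct summand of $M$. As $M$ has no $L'$-top, $N=0$. For $i\in L'$, Calabi--Yau duality now gives $\RHom(S_i,M)=0$, so $t_iM\cong M$ by (P1).

By Lemma \ref{lem:convex}, $g_M$ is then invariant under $W_{L'}$. For $\theta\neq0$ the vector $-\theta$ is the sum of the $w\theta$ over $1\ne w\in W_{L'}$. Hence $g_M(-\theta)\le0$.
\end{proof}

\subsection{Flat simplices}
Fix $E\in\D$ and a real number $c>0$. For a vertex $v$ of $\X(E)$ put
\[
g(v)=\dim\Hom(P_v,E)-c\,\delta_v.
\]

\begin{definition}
A simplex $\sigma$ of $\X(E)$ is \emph{flat} if $g$ vanishes on its vertices. Its \emph{lower link} $\low(\sigma)$ is the full subcomplex of its link in $\X(E)$ on the vertices with $g<0$. A flat simplex is \emph{minimal} if its lower link is empty.
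\end{definition}

Let $\sigma$ be flat of cotype $K$, and let $z\in U(\sigma)$. The chambers in $[z,z^+]$ span a sphere $\Ap(z)$ in the link of $\sigma$ in $\X(E)$. We call it the \emph{apartment} of $z$. We identify the cone over it with
\[
V^z=\{\theta\in V_K:(\theta,\alpha_j)=0\text{ for }j\in J_z\}.
\]
Under this identification, the vertex of type $i$ of the chamber with braid $b_zt_w$ goes to $w\omega_i$. We extend $g$ linearly over the cone of each simplex.

\begin{lemma}\label{lem:ap}
If $E_z^k\in\D^{\le0}$ and $M=H^0(E_z^k)$, then $g=g_M$ on $V^z$.
\end{lemma}

\begin{proof}
Let $v$ be the vertex at $w\omega_i$ and put $M'=H^0(t_w^{-1}M)$. Then $\Hom(P_v,E)=e_iM'$. Flatness of $\sigma$ says that $[M']-c\delta\in V_K$. Hence
\[
g(v)=(\omega_i,[M']-c\delta)=(\omega_i,[M'])=g_M(w\omega_i).
\]
Both functions are linear on the cone of each simplex.
\end{proof}

\section{Main result}

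\begin{theorem}\label{thm:main}
Let $\Delta$ be an extended Dynkin diagram of type ADE and let $|\Delta\setminus J|\ge2$.
\begin{enumerate}
\item The complex $\X$ is contractible, and so is every non-empty $\X(E)$. In particular, $\mathcal M_J$ is a $K(\pi,1)$.
\item For every lift $\Lambda$ of $e\Pi e$, the map $z\m\mapsto T_z$ is a bijection from $Z$ onto the set of silting complexes reachable from $\Lambda$ by irreducible mutations.
\item In the setting of Theorem \ref{thm:flop}, the homomorphism $\rho$ is injective, even after restriction to $\D_X$. The space $\Stab^\circ_n$ is the universal cover of $\mathcal M_J$ and is contractible.
\end{enumerate}
\end{theorem}

We deduce the theorem from two local statements, which are proved in Sections \ref{sec:low} and \ref{sec:min}. Both hold for all $E$ and $c$.

\begin{proposition}\label{prop:A}
Let $\sigma$ be flat. Then $\low(\sigma)$ is empty or contractible. Suppose in addition that $U(\sigma)$ has a least element $z$. If $g\ge0$ on the vertices of $\Ap(z)$, then $g\ge0$ on all vertices of the link of $\sigma$ in $\X(E)$. The same holds with strict inequalities.
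\end{proposition}

\begin{proposition}\label{prop:B}
Let $\sigma\subset\tau$ be flat simplices. If $\tau$ is minimal, then so is $\sigma$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Call an inclusion of complexes \emph{good} if it is a homotopy equivalence onto a union of connected components. Good inclusions are closed under finite and countable composition.

\smallskip
\noindent I. \emph{Sublevel sets.} Let $F_c(E)$ be the full subcomplex of $\X(E)$ on the vertices with $\dim\Hom(P_v,E)/\delta_v\le c$. Define $F_{<c}(E)$ similarly. We claim that $F_{<c}(E)\subset F_c(E)$ is good for $c>0$.

The flat simplices form a subcomplex. A flat simplex containing a minimal one is clearly minimal. Together with Proposition \ref{prop:B}, this shows that in each component of the flat subcomplex either all simplices are minimal or none is. A component of the first kind is a component of $F_c(E)$. For the other components, add the flat simplices $\sigma$ in order of increasing dimension. Each step attaches the join $\sigma*\low(\sigma)$ along $\partial\sigma*\low(\sigma)$. Both are contractible by Proposition \ref{prop:A}, which proves the claim.

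The normalised heights lie in $\frac1{60}\mathbb Z_{\ge0}$, so $F_c(E)\subset\X(E)$ is good for all $c\ge0$. Next, $\X(E)=F_0(E[1])$, and $\X$ is the union of the $\X(E[r])$. Therefore $F_c(E)\subset\X$ and $\X(E)\subset\X$ are good. Since $\X$ is connected, \emph{each of these subcomplexes is empty or homotopy equivalent to $\X$.}

\smallskip
\noindent II. \emph{A sublevel set with one vertex.} Let $v$ be a vertex of type $i_0$ of a chamber $z$. Put $K=\Delta\setminus\{i_0\}$ and
\[
E=b_z\Big(S_{i_0}\oplus\bigoplus_{i\in K\setminus J_z}S_i^{\oplus7}\Big),\qquad c=1/\delta_{i_0}.
\]
Then $v$ is flat, and $z$ is the least element of $U(v)$ as in the proof of Lemma \ref{lem:bound}. Write $\theta_i=(\theta,\alpha_i)$. Lemma \ref{lem:ap} with $k=0$ and the relation $(\theta,\delta)=0$ give
\[
g(\theta)=\sum_{i\in K\setminus J_z}\Big(7\max(\theta_i,0)-\frac{\delta_i}{\delta_{i_0}}\theta_i\Big)\qquad(\theta\in V^z).
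\]
This is positive for $\theta\ne0$. By Proposition \ref{prop:A}, the vertex $v$ is isolated in $F_c(E)$. By step I, $F_c(E)=\{v\}$ and $\X$ is contractible. With Lemma \ref{lem:nerve}, this proves (1).

If $P_{v'}\cong P_v$, then $v'\in F_c(E)$, so $v'=v$. A chamber is determined by its vertices, so $z\mapsto P_z$ is injective. Now (2) follows from Lemma \ref{lem:mut}.

\smallskip
\noindent III. \emph{Threefolds.} Let $\gamma$ be a loop at $A_*$. The complex $T=\rho(\gamma)^{-1}(\Lambda)$ is obtained from $\Lambda$ by mutating along $\gamma$, with a left mutation for each positive crossing. So $T=T_z$, where $z$ is the complex conjugate of $\gamma$.

Suppose that $\rho(\gamma)$ fixes the simple $\Lambda$-modules. Then $\Hom(T,S[p])\cong\Hom(\Lambda,S[p])$ for every simple $S$ and every $p$. Looking at the minimal form of $T$, we get $T\cong\Lambda$. By (2), $z$ is trivial, and hence so is $\gamma$. Theorem \ref{thm:flop}(3) and part (1) give the remaining assertions.
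\end{proof}

\section{Lower links}\label{sec:low}

Let $\sigma$ be flat of cotype $K$, and assume for now that $U(\sigma)$ has a least element. List the elements of $U(\sigma)$ as $z^{(0)},z^{(1)},\dots$ in order of non-decreasing length, and put
\[
Y_r=\Ap(z^{(0)})\cup\dots\cup\Ap(z^{(r)}).
\]
By Lemma \ref{lem:conn}(1), the union of the $Y_r$ is the link of $\sigma$ in $\X(E)$.

\subsection{Adding one apartment}
Fix $r\ge1$ and write $z=z^{(r)}$. The set $D=\{i\in K\setminus J_z:z_i\in U(\sigma)\}$ is non-empty, and $M_z$ has no $(J_z\cup D)$-top. For $i\in D$ let $H_i=\{\theta\in V^z:(\theta,\alpha_i)\ge0\}$.

\begin{lemma}\label{lem:shell}
The cone over $\Ap(z)\cap Y_{r-1}$ is $\bigcup_{i\in D}H_i$.
\end{lemma}

\begin{proof}
The chambers of $\Ap(z)$ in $H_i$ are those in $[z,(z_i)^+]$, and they belong to $\Ap(z_i)\subset Y_{r-1}$.

Conversely, let $\eta$ be a simplex of $\Ap(z)\cap\Ap(z')$, where $z'$ precedes $z$ in the list. Then $z\wedge z'\in U(\sigma)$ and $z\wedge z'<z$, so $z\wedge z'\le z_i$ for some $i\in D$. Choose $u\in[z,z^+]$ and $u'\in[z',z'^+]$ containing $\eta$. Since $u\wedge u'\le(z\wedge z')^+\le(z_i)^+$, we have
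\[
u\wedge u'\le u\wedge(z_i)^+\le u.
\]
By Theorem \ref{thm:De}(3), the middle chamber contains $\eta$. It lies in $[z,(z_i)^+]$.
\end{proof}

Thus the cone over $Y_r$ is obtained from the cone over $Y_{r-1}$ by attaching
\[
Q=\{\theta\in V^z:(\theta,\alpha_i)\le0\text{ for }i\in D\}
\quad\text{along}\quad
\partial Q=Q\cap\bigcup_{i\in D}H_i.
\]
Lemma \ref{lem:fold} applies to every $\theta\in Q$, with $M=M_z$ and $L=J_z\cup D$. We keep its notation $\theta=\theta'+\theta''$.

\subsection{Proof of Proposition \ref{prop:A}}
For a subcomplex of the link, the part of its cone where $g<0$ is homotopy equivalent to the full subcomplex on its negative vertices. This equivalence is compatible with inclusions.

The homotopy $\theta\mapsto\theta'+s\theta''$ preserves $Q$ and $\partial Q$. By Lemmas \ref{lem:fold}(1) and \ref{lem:ap}, it also preserves the condition $g<0$. So the negative parts of $Q$ and of $\partial Q$ both deformation retract onto the negative part of $V_L^\perp\subset V^z$. Hence the negative part of $Y_{r-1}$ includes into that of $Y_r$ by a homotopy equivalence, also when they are empty. The negative part of the cone over $Y_0$ is convex. So $\low(\sigma)$ is empty or contractible, and it is empty if $g\ge0$ on $Y_0$.

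For the strict version, suppose that $g(\theta)\le0$ at a non-zero point $\theta$ of the cone over $Y_r$, with $r$ as small as possible. If $r\ge1$, then $\theta\in Q\setminus\partial Q$. If $\theta'\ne0$, then $g(\theta')\le0$. If $\theta'=0$, then $g(-\theta)\le0$ by Lemma \ref{lem:fold}(2). In both cases we have found such a point in some $H_i$, contradicting Lemma \ref{lem:shell}. So $r=0$, as required.

Finally, drop the assumption that $U(\sigma)$ has a least element. By Lemma \ref{lem:bound}, every finite subcomplex of $\low(\sigma)$ lies in the lower link of $\sigma$ for a suitable $E\oplus E'$ for which the assumption holds. That lower link is contained in $\low(\sigma)$, and it is empty or contractible. Hence so is $\low(\sigma)$. \qed

\section{Minimal simplices}\label{sec:min}

It remains to prove Proposition \ref{prop:B}. Suppose that $\sigma\subsetneq\tau$ are flat, that $\tau$ is minimal, and that $v$ is a vertex of $\low(\sigma)$. Apply Lemma \ref{lem:bound} to $\sigma$ and to the vertices of $\tau$ together with $v$. Adding $E'$ can only shrink $\X(E)$ and increase $g$, so our hypotheses persist. We may therefore assume that $U(\sigma)$ has a least element. The same then holds for every simplex of $\X(E)$ containing $\sigma$.

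\subsection{The case $J=\varnothing$}
Here chambers are braids and $M_z=H^0(z^{-1}E)$. We use induction on the size of the cotype $K$ of $\sigma$. Call a simplex $\eta$ of the link of $\sigma$ flat or minimal if $\sigma\cup\eta$ is. By the induction hypothesis, minimality is constant on each connected component of the flat part of the link.

Choose a minimal $\eta$ contained in $Y_r$, with $r$ as small as possible, and put $z=z^{(r)}$. Let $\theta\in V^z=V_K$ be an interior point of the cone over $\eta$. The convex function $g$ has a local minimum at $\theta$ with value $0$, so $g\ge0$ on $V_K$. If $r=0$, then Proposition \ref{prop:A} contradicts the existence of $v$. So $r\ge1$, and by Lemma \ref{lem:shell} we have $(\theta,\alpha_i)<0$ for all $i\in D$. There are two cases.

\begin{enumerate}
\item \emph{Suppose that $\theta'\neq0$.} By Lemma \ref{lem:fold}(1), the function $g$ vanishes on the segment from $\theta$ to $\theta'$. This segment avoids the origin. As $g\ge0$ on $V_K$, all simplices whose open cones it meets are flat. So the simplex carrying $\theta'$ is minimal. It lies in $Y_{r-1}$, which contradicts the choice of $r$.

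\item \emph{Suppose that $\theta'=0$.} Choose $i\in D$ with $a_i\neq0$. Then $t_iM_z\cong M_z$ by Lemma \ref{lem:fold}(2).

Let $u$ be the least chamber of $\X(E)$ containing $\sigma\cup\eta$. Since $\eta\subset\Ap(z)$, we have $u\le z^+$. Hence $z\wedge u\le u\le(z\wedge u)^+$, so $\eta\subset\Ap(z\wedge u)$. The choice of $r$ forces $z\wedge u=z$. Thus $u=zt_w$ with $w\in W_K$.

As $(\theta,\alpha_i)<0$, we can write $t_w=t_it_{w'}$ with $w'$ shorter than $w$. Put $u'=zt_{w'}$. By (P2),
\[
M_u=H^0(t_{w'}^{-1}t_i^{-1}M_z)\cong H^0(t_{w'}^{-1}M_z)=M_{u'}.
\]
Let $\eta'$ be the face of $u'$ with the same types as $\eta$. It is flat, because $M_u\cong M_{u'}$. By Lemma \ref{lem:conn}(3), $u'$ is the least element of $U(\sigma\cup\eta')$. By Lemma \ref{lem:ap}, the function $g$ is the same on the apartments of $u$ and $u'$ in the links of $\sigma\cup\eta$ and $\sigma\cup\eta'$. So $\eta'$ is minimal by Proposition \ref{prop:A}. But $u'$ lies in $H_i$, so $\eta'\subset Y_{r-1}$. This again contradicts the choice of $r$.
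\end{enumerate}

\subsection{Finishing the proof}
Now let $J$ be arbitrary. Let $K'$ be the cotype of $\tau$ and let $z$ be the least element of $U(\tau)$. Put $b=b_zt_{J_z}^k$, where $k$ is as in the definition of $M=M_z=H^0(b^{-1}E)$. By Lemma \ref{lem:conn}, $M$ has no $J_z$-top, and $\Hom(M,S_i)\ne0$ for all $i\in K'\setminus J_z$.

Since $\tau$ is minimal, $g_M\ge0$ on $V^z\subset V_{K'}$. By Lemma \ref{lem:fold}(1) with $L=J_z$, we get $g_M\ge0$ at every point of $V_{K'}$ that pairs non-positively with all $\alpha_j$, $j\in J_z$. For an arbitrary $\theta\in V_{K'}$ put $\theta_j^+=\max((\theta,\alpha_j),0)$. Then $\theta-\sum_{j\in J_z}\theta_j^+\omega_j$ is such a point. So for a large integer $m$, sublinearity gives
\begin{equation}\label{eq:last}
0\le g_M\Big(\theta-\sum_{j\in J_z}\theta^+_j\omega_j\Big)\le g_M(\theta)+m\sum_{j\in J_z}\theta_j^+\qquad\text{for all }\theta\in V_{K'}.
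\end{equation}

Put $\widetilde E=E\oplus b\big(\bigoplus_{j\in J_z}S_j^{\oplus m}\big)$. By (B1), the new summand receives no morphisms of any degree from the complexes attached to the vertices of $\X_J$. So the images $\hat\sigma\subset\hat\tau$ of $\sigma\subset\tau$ in $\X_\varnothing$ are flat simplices of $\X_\varnothing(\widetilde E)$, and the image of $v$ lies in $\low(\hat\sigma)$.

The chamber $b$ of $\X_\varnothing$ lies in $\X_\varnothing(\widetilde E)$ and contains $\hat\tau$. Its module is $M\oplus\bigoplus_{j\in J_z}S_j^{\oplus m}$, which maps onto $S_i$ for every $i\in K'$. So $b$ is the least element of $U(\hat\tau)$. On its apartment, $g$ is the right side of \eqref{eq:last}. By Proposition \ref{prop:A}, the simplex $\hat\tau$ is minimal. This contradicts the case $J=\varnothing$, and completes the proofs of Proposition \ref{prop:B} and Theorem \ref{thm:main}. \qed

\end{document}
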